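\documentclass[reqno,10pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,allcolors=blue]{hyperref}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\LL}{\mathrm{L}}
\newcommand{\WW}{\mathrm{W}}
\newcommand{\YY}{\mathrm{Y}}
\newcommand{\G}{\Gamma}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Riem}{\operatorname{Riem}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

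\begin{document}

\title[Isometric embeddings of closed manifolds of minimal regularity]{Isometric embeddings of closed manifolds of minimal regularity:\\ Failure of the $C^2$ Nash Theorem and the Sharp $\LL^p$-based Theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Nash proved that a closed manifold with a Riemannian metric of class $C^k$ has an isometric embedding of class $C^k$ in a Euclidean space when $k=1$ or $k\ge3$. We settle the remaining case $k=2$ in the negative. For a generic $C^2$ metric on any closed manifold of dimension $d\ge2$, no open set admits an isometric immersion of class $C^{1,1}$, even into a Hilbert space. We then show that the embedding theorem is restored, in sharp form, on the Lebesgue scale: for $d<q<\infty$, a metric is induced by an embedding of class $\WW^{2,q}$ if and only if it belongs to $\WW^{1,q}$ and its curvature belongs to $\LL^{q/2}$. This also determines which such metrics can be realized by a submanifold on which the Laplace--Beltrami problem has $\WW^{2,q}$-regularity.
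\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

Let $M$ be a smooth, closed and connected manifold of dimension $d\ge2$, and let $g$ be a Riemannian metric on $M$ of limited regularity. Our subject is the \emph{isometric embedding problem}: find an integer $N$ and an embedding $u:M\to\RR^N$ such that, in local coordinates,
\begin{equation}\label{eq:iso}
\partial_iu\cdot\partial_ju=g_{ij},\qquad 1\le i,j\le d.
\end{equation}
We call the submanifold $\G=u(M)$ a \emph{realization} of $(M,g)$.

Much of the analysis and approximation of PDEs on manifolds is carried out on a realization, by means of tangential calculus \cite{DE,BDN}. The second fundamental form enters this calculus as soon as two derivatives are taken, and so the classes $C^2$ and $C^{1,1}$ are the usual setting for strong solutions. Benavides, Nochetto and Shakipov \cite{BNS} recently set out to find the least regularity of $\G$ that the $\LL^p$-based elliptic theory requires. They prove $\WW^{2,p}$-regularity for all $p\in(1,\infty)$ on closed hypersurfaces of class $C^{1,1}$. This leads to a more basic question: if the codimension is free, which Riemannian manifolds have a realization with bounded, or $q$-integrable, second fundamental form?

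The first instance of this question goes back to Nash. His theorems \cite{Nash54,Nash56} produce a $C^k$ solution of \eqref{eq:iso} from a $C^k$ metric for every integer $k\ge1$ except $k=2$. We pursue three goals:
\begin{itemize}
\item to show that the statement is false for $k=2$, locally and in every codimension;
\item to characterize, for $d<q<\infty$, the metrics for which \eqref{eq:iso} has a solution in $\WW^{2,q}$;
\item to deduce which manifolds have a realization that supports the second-order elliptic theory.
\end{itemize}

\subsection{Preliminary notation}

We write $\|\cdot\|_{m,q;\Omega}$ for the norm of $\WW^{m,q}(\Omega)$, and omit $\Omega$ when it is clear. We fix a finite cover of $M$ by coordinate balls $\cV_i$ whose charts extend smoothly to neighborhoods of $\overline{\cV_i}$. Norms of maps and tensors on $M$ are sums of the norms of their components in these charts. For a scalar function $f$, the symbol $|D^2f|$ denotes the operator norm of its Hessian. A map is of class $C^{1,1}$ if its first derivatives are locally Lipschitz. Since a continuous image of an open subset of $M$ is separable, every Hilbert space target may be taken to be $\ell^2$. A subset of a Baire space is \emph{meager} if it is a countable union of nowhere dense sets; its complement is then dense.

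\subsection{Background}

Jacobowitz \cite{Jac} extended Nash's theorem to the H\"older classes $C^\beta$ with $\beta>2$, and G\"unther \cite{Gun} reduced the underlying perturbation problem to Schauder estimates and a contraction. For $0<\beta\le2$, K\"all\'en \cite{Kal} obtained embeddings of class $C^\alpha$ for every $\alpha<1+\beta/2$. For a $C^2$ metric this falls just short of two derivatives. The $C^2$ case is thus the common endpoint of the two theories. It is recorded as open in the survey of De Lellis \cite{DL}; see Gromov \cite{Gro} for the surrounding questions. We are not aware of an earlier solution, nor of a theorem providing $\WW^{2,q}$ embeddings for all $C^2$ metrics.

G\"unther's argument shows where the difficulty lies. It applies a Calder\'on--Zygmund operator to an expression that is quadratic in $D^2u$. Such operators are unbounded on $C^0$ and $\LL^\infty$, whereas $\LL^q$ is not an algebra for finite $q$.

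Pogorelov \cite{Pog} found a $C^{2,1}$ metric on a disk with no local $C^2$ realization in $\RR^3$. By \cite{Jac}, this obstruction disappears in higher codimension. Closer to our method are the continuous densities of Burago and Kleiner \cite{BK} and McMullen \cite{McM} that are not Jacobians of bi-Lipschitz maps, and the work of Tak\'a\v{c} \cite{Tak} on sums of Jacobians. These results do not apply here: the leading part of the curvature of a planar $C^2$ metric is the divergence of a $C^1$ field, and so it \emph{is} a sum of two Jacobians of $C^1$ maps. We borrow from \cite{BK,McM} the principle of forcing a fixed gain at each of many scales. The nested oscillations that we use are of the kind found in Ornstein's non-inequality \cite{Orn} and in its proof by laminates \cite{CFM}.

Immersions of class $\WW^{2,q}$ with $q>d$ form the natural class for the compactness theorems of Langer \cite{Lan} and Breuning \cite{Bre}. We refer to Martino and Rivi\`ere \cite{MR} for the critical case and for the literature on reconstructing a Sobolev immersion from \emph{both} fundamental forms. In \eqref{eq:iso} only the first one is given.

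\subsection{Statement of the main results}

The first two results concern bounded second derivatives.

\begin{thm}[failure of the $C^2$ Nash theorem]\label{thm:fail}
Consider the $C^2$ metrics on $M$ for which some nonempty open subset of $M$ admits an isometric immersion of class $C^{1,1}$ into a Hilbert space. They form a meager subset of the space of $C^2$ metrics. The same is true within the space of $C^2$ metrics conformal to a given smooth metric.

In particular, $M$ carries a $C^2$ metric with no isometric immersion of class $C^2$ into any $\RR^N$.
\end{thm}

We derive this from a statement about smooth metrics. It implies that bounds on the curvature and the injectivity radius give no control of the least possible extrinsic curvature, even near the round sphere or a flat torus.

\begin{thm}[smooth metrics that force large extrinsic curvature]\label{thm:smooth}
Let $g_0$ be a smooth metric on $M$, let $\cO\subseteq M$ be open and nonempty, and let $\delta,\Lambda>0$. There is a smooth metric $g$, conformal to $g_0$ and equal to $g_0$ outside $\cO$, such that $\|g-g_0\|_{C^2}\le\delta$ and the second fundamental form $B$ of every $C^{1,1}$ isometric immersion of $(\cO,g)$ into a Hilbert space satisfies $\|B\|_{\LL^\infty(\cO)}>\Lambda$.
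\end{thm}

If $u\in\WW^{2,q}$, the Gauss equation places the curvature tensor of $g$ in $\LL^{q/2}$. The next result says that for finite $q$ there is no further obstruction. The tensor $\Riem(g)$ is understood in the sense of distributions; see \eqref{eq:riem}.

\begin{thm}[sharp $\WW^{2,q}$ embedding theorem]\label{thm:embed}
Let $d<q<\infty$ and let $g$ be a continuous Riemannian metric on $M$. The following are equivalent:
\begin{enumerate}
\item[(i)] there is an isometric embedding $u\in\WW^{2,q}(M;\RR^N)$ for some $N$;
\item[(ii)] $g\in\WW^{1,q}$ and $\Riem(g)\in\LL^{q/2}$.
\end{enumerate}
In this case $N$ can be chosen to depend only on $M$ and $q$.
\end{thm}

Thus a metric of class $\WW^{2,p}$ with $d/2<p<\infty$ has an isometric embedding of class $\WW^{2,2p}$, and the exponent $2p$ cannot be improved in general. A $C^2$ metric has one of class $\WW^{2,q}$ for each finite $q$. By Theorem \ref{thm:fail}, the implication (ii)$\Rightarrow$(i) fails for $q=\infty$.

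We finally return to the elliptic theory. On a $C^1$ realization $\G$ the tangential gradient is $\nabla_\G v=\sum_{i,j}g^{ij}\partial_jv\,\partial_iu$. We say that $\G$ has \emph{$\WW^{2,r}$-regularity} if, for every $f\in\LL^r(\G)$ with zero mean, the equation $-\Delta_\G v=f$ has a weak solution $v\in\WW^{1,r}(\G)$ with
\begin{equation}\label{eq:reg}
\|v\|_{0,r}+\|\nabla_\G v\|_{1,r}\le C\|f\|_{0,r}.
\end{equation}
The left-hand side is equivalent to the parametrization-free $\WW^{2,r}$-norm used in \cite{BNS}.

\begin{thm}[realizations with $\WW^{2,q}$-regularity]\label{thm:LB}
Let $d<q<\infty$ and let $g\in\WW^{1,q}$ be a Riemannian metric. Then $(M,g)$ has a $C^1$ realization with $\WW^{2,q}$-regularity if and only if $\Riem(g)\in\LL^{q/2}$. In that case the realization of Theorem \ref{thm:embed} has $\WW^{2,r}$-regularity for all $r\in(1,q]$.
\end{thm}

The codimension in Theorems \ref{thm:embed} and \ref{thm:LB} is large, and we do not try to minimize it. We also do not treat $q\le d$, and we do not characterize the metrics that have a $C^{1,1}$ realization.

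Section \ref{sec:geo} collects the geometric identities we need, and Section \ref{sec:spaces} introduces a space of tensors adapted to condition (ii). The proofs occupy Section \ref{sec:main}: Theorems \ref{thm:fail} and \ref{thm:smooth} in Section \ref{sec:non}, Theorem \ref{thm:embed} in Section \ref{sec:exist}, and Theorem \ref{thm:LB} in Section \ref{sec:LB}. Appendices \ref{app:comp} and \ref{app:trunc} contain a compactness lemma and a truncation lemma.

\section{Preliminaries on differential geometry}\label{sec:geo}

For maps $u,z$ into the same Hilbert space we set
\[
(du\odot dz)_{ij}:=\tfrac12(\partial_iu\cdot\partial_jz+\partial_ju\cdot\partial_iz),\qquad du^2:=du\odot du.
\]
Then \eqref{eq:iso} reads $du^2=g$, and a map $(u,z)$ into an orthogonal sum induces $du^2+dz^2$.

In a chart, the \emph{linearized curvature} of a symmetric tensor $E$ is
\begin{equation}\label{eq:R}
(\cR E)_{ijkl}:=\tfrac12\big(\partial_{jk}E_{il}+\partial_{il}E_{jk}-\partial_{jl}E_{ik}-\partial_{ik}E_{jl}\big).
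\end{equation}
When $E=du^2$ the third derivatives of $u$ cancel, and we obtain the \emph{Gauss identity}
\begin{equation}\label{eq:gauss}
(\cR\,du^2)_{ijkl}=\partial_{ik}u\cdot\partial_{jl}u-\partial_{il}u\cdot\partial_{jk}u.
\end{equation}
By mollification it holds in the sense of distributions for $u\in\WW^{2,2}_{\mathrm{loc}}$ with values in $\ell^2$. Polarization gives
\begin{equation}\label{eq:polar}
|\cR(du\odot dz)|\le C|D^2u|\,|D^2z|\qquad\text{a.e.}
\end{equation}

Let $\Upsilon^a_{ij}$ be the Christoffel symbols of $g$. The curvature tensor is
\begin{equation}\label{eq:riem}
\Riem(g)_{ijkl}=(\cR g)_{ijkl}-\sum_{a,b}g_{ab}\big(\Upsilon^a_{ik}\Upsilon^b_{jl}-\Upsilon^a_{il}\Upsilon^b_{jk}\big).
\end{equation}
This is a distribution if $g\in\WW^{1,q}$ with $q>d$. The last sum is then in $\LL^{q/2}$, so $\Riem(g)\in\LL^{q/2}$ if and only if $\cR g\in\LL^{q/2}$ in each chart. The second fundamental form of an isometric immersion $u$ is the normal part of its Hessian:
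\begin{equation}\label{eq:B}
B_{ij}=\partial_{ij}u-\sum_a\Upsilon^a_{ij}\partial_au.
\end{equation}

A smooth map $u_0:M\to\RR^{N_0}$ is \emph{free} if the vectors $\partial_iu_0$ and $\partial_{ij}u_0$, $i\le j$, are linearly independent at every point. If $y=(y_a)$ is any smooth embedding of $M$, then the map with components $y_a$ and $y_ay_b$ is free. Let $u_0$ be free, and let $v_i$ and $m_{ij}=m_{ji}$ be compactly supported in a chart. As in \cite{Nash56}, we solve the algebraic system $w\cdot\partial_iu_0=v_i$, $w\cdot\partial_{ij}u_0=-\frac12m_{ij}$ for $w$ in the span of these vectors. Then $w$ is a linear combination of the $v_i$ and $m_{ij}$ with smooth vector coefficients, and
\begin{equation}\label{eq:free}
2(du_0\odot dw)_{ij}=\partial_iv_j+\partial_jv_i+m_{ij}.
\end{equation}

\section{Sobolev spaces of metrics on \texorpdfstring{$M$}{M}}\label{sec:spaces}

In this section and in Section \ref{sec:exist} we fix $q\in(d,\infty)$ and write $p:=q/2$. Note that $p>d/2\ge1$.

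\begin{definition}[tensors with integrable curvature]
The space $\YY$ consists of the symmetric $2$-tensors $E$ on $M$ with
\[
\|E\|_\YY:=\|E\|_{1,q;M}+\sum_i\|\cR E\|_{0,p;\cV_i}<\infty.
\]
We denote its closed unit ball by $\cK$.
\end{definition}

By \eqref{eq:riem}, condition (ii) of Theorem \ref{thm:embed} means precisely that $g\in\YY$.

\begin{lemma}[properties of $\YY$]\label{lem:Y}\leavevmode
\begin{enumerate}
\item[(i)] The set $\cK$ is compact in $C^0$. A uniformly convergent sequence in $\cK$ converges weakly in $\YY$.
\item[(ii)] For tensors supported in a fixed compact subset of $\cV_i$, the norm of $\YY$ is equivalent to $\|\nabla E\|_{0,q;\cV_i}+\|\cR E\|_{0,p;\cV_i}$. Multiplication by a smooth function is bounded on $\YY$, and smooth tensors are dense in $\YY$.
\item[(iii)] We have $\|E\|_\YY\le C\|E\|_{2,p}$ and $\|du\odot dz\|_\YY\le C\|u\|_{2,q}\|z\|_{2,q}$.
\end{enumerate}
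\end{lemma}

\begin{proof}
The space $\YY$ is isomorphic to a closed subspace of a product of reflexive Lebesgue spaces, and it embeds compactly in $C^0$ because $q>d$. This gives (i).

Up to terms of order at most one, \eqref{eq:R} agrees with the same expression written with the covariant derivatives of a smooth connection. Hence $\cR$ commutes with changes of chart, and with multiplication by smooth functions, up to terms bounded in $\LL^p$ by $C\|E\|_{1,q}$. It commutes exactly with mollification in a chart. Together with the Poincar\'e inequality and a partition of unity, this proves (ii).

Part (iii) follows from the embedding $\WW^{2,p}\subseteq\WW^{1,2p}$, from \eqref{eq:polar}, and from the fact that $\WW^{1,q}$ is an algebra.
\end{proof}

Elements of $\YY$ have only one derivative. The next result recovers the second one modulo terms of the form \eqref{eq:free}. It is a linear version of the passage to harmonic coordinates \cite{DK}, and it plays the role of the main identity in \cite{Gun}.

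\begin{proposition}[splitting]\label{prop:split}
Let $u_0:M\to\RR^{N_0}$ be free. There are a bounded linear operator $T:\YY\to\WW^{2,q}(M;\RR^{N_0})$ and finitely many linear operators $f_\alpha:\YY\to\WW^{2,p}(M)$ of norm at most one such that
\begin{equation}\label{eq:split}
E=2\,du_0\odot d(TE)+\sum_\alpha f_\alpha(E)\,d\varphi_\alpha^2,\qquad\forall E\in\YY.
\end{equation}
Here $f_\alpha(E)$ is supported in a fixed compact subset of one of the charts $\cV_i$, and $\varphi_\alpha$ is a linear function of the coordinates of that chart. Neither $f_\alpha$ nor $\varphi_\alpha$ depends on $u_0$.
\end{proposition}

\begin{proof}
After using a partition of unity we may assume that $E$ is supported in a fixed compact subset $K$ of a chart, and regard it as a tensor on $\RR^d$. Put $\beta_i:=\sum_j(\partial_jE_{ij}-\frac12\partial_iE_{jj})\in\LL^q$ and $\rho_{ik}:=2\sum_j(\cR E)_{ijkj}\in\LL^p$. By \eqref{eq:R},
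\[
\rho_{ik}=-\Delta E_{ik}+\partial_i\beta_k+\partial_k\beta_i.
\]
The operator $G:=(1-\Delta)^{-1}$ is bounded from $\LL^r(\RR^d)$ to $\WW^{2,r}(\RR^d)$ for $1<r<\infty$. With $v:=-G\beta\in\WW^{2,q}$ we obtain $E_{ik}=G(E_{ik}+\rho_{ik})+\partial_iv_k+\partial_kv_i$. We multiply by a smooth cutoff $\zeta$ that is supported in the chart and equals one on $K$. This yields
\[
E_{ik}=\partial_i(\zeta v_k)+\partial_k(\zeta v_i)+E'_{ik},\qquad
E'_{ik}:=\zeta G(E_{ik}+\rho_{ik})-v_k\partial_i\zeta-v_i\partial_k\zeta,
\]
with $\|E'\|_{2,p}\le C\|E\|_\YY$. Define $TE$ by \eqref{eq:free} with data $\zeta v$ and $m=0$. Finally, expand $E'$ in the basis $\{d(x_i+x_j)^2\}_{i\le j}$ of the symmetric matrices. Rescaling these linear functions makes the norms of the coefficient operators at most one.
\end{proof}

\section{The embedding theory}\label{sec:main}

\subsection{Nonexistence of \texorpdfstring{$C^{1,1}$}{C1,1} immersions}\label{sec:non}

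We only use one component of \eqref{eq:gauss}, on a two-dimensional slice. In this subsection $Q:=(-1,1)^2$, integrals are taken over $Q$, and subscripts on maps denote partial derivatives.

Fix $\Lambda\ge1$. For $f\in\LL^\infty(Q)$, let $\cA(f)$ be the set of maps $u\in C^1(\overline Q;\ell^2)$ such that $u_1$ and $u_2$ are $\Lambda$-Lipschitz and
\begin{equation}\label{eq:MA}
u_{11}\cdot u_{22}-|u_{12}|^2=f\qquad\text{a.e.~in }Q.
\end{equation}
For a continuous weight $\mu\ge0$ on $\overline Q$ we define
\[
\cE(f,\mu):=\inf_{u\in\cA(f)}\int|u_{11}|^2\mu .
\]
If $\cA(f)$ is empty, then $\cE(f,\mu)=\infty$. Otherwise $\cE(f,\mu)\le\Lambda^2\int\mu$. We will violate this bound by making $f$ and $\mu$ oscillate together.

\begin{lemma}[effect of one oscillation]\label{lem:osc}
Assume $\int\mu\le2$. Let $\chi\ge0$ be smooth and $2\pi$-periodic with mean one, let $\xi\in\RR^2\setminus\{0\}$, and put $\chi^j(x):=\chi(j\xi\cdot x)$. Suppose that $f^j\rightharpoonup f$ weakly-$*$ in $\LL^\infty(Q)$, and set $\cE_\infty:=\liminf_{j\to\infty}\cE(f^j,\chi^j\mu)$.
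\begin{enumerate}
\item[(i)] If $|\chi-1|\le\tau\le\frac12$, then $\cE_\infty\ge\cE(f,\mu)-4\Lambda^2\tau^2$.
\item[(ii)] If $\xi=(\eps,1)$ with $|\eps|\le1$, and $\chi^j(f^j-f)\rightharpoonup a$ weakly-$*$ in $\LL^\infty(Q)$, then
\[
\cE_\infty\ge\cE(f,\mu)+2\eps^2\int a\mu-32\Lambda^2|\eps|^3.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume $\cE_\infty<\infty$. Along a subsequence, choose $u^j\in\cA(f^j)$ with $\int|u^j_{11}|^2\chi^j\mu\to\cE_\infty$. These properties survive if we subtract affine maps and compose with linear isometries. By Lemma \ref{lem:comp} (compactness) we may therefore assume that $u^j\to u$ in $C^1(\overline Q;\ell^2)$. Identity \eqref{eq:gauss} lets us pass to the limit in \eqref{eq:MA}, so $u\in\cA(f)$.

Write $w:=u^j-u$, omitting the index. The second derivatives of $w$ are bounded by $2\Lambda$ and tend weakly to zero in $\LL^2(Q;\ell^2)$. Since $\chi^j\rightharpoonup1$ weakly-$*$, we have $\int|u_{11}|^2\chi^j\mu\to\int|u_{11}|^2\mu$, whence
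\begin{equation}\label{eq:expand}
\cE_\infty\ge\cE(f,\mu)+\liminf_{j\to\infty}\int\big(2u_{11}\cdot w_{11}+|w_{11}|^2\big)\chi^j\mu.
\end{equation}

\smallskip\noindent\textbf{Part (i).} We have
\[
\big(2u_{11}\cdot w_{11}+|w_{11}|^2\big)\chi^j\ge2u_{11}\cdot w_{11}-2\tau\Lambda|w_{11}|+\tfrac12|w_{11}|^2\ge2u_{11}\cdot w_{11}-2\Lambda^2\tau^2.
\]
The claim follows because $\int u_{11}\cdot w_{11}\,\mu\to0$.

\smallskip\noindent\textbf{Part (ii).} Along a further subsequence, $\chi^jw_{22}\rightharpoonup b$ in $\LL^2(Q;\ell^2)$. From $|\chi^jw_{22}|\le2\Lambda\chi^j$ we get $|b|\le2\Lambda$. The operator $\partial_1-\eps\partial_2$ annihilates $\chi^j$, and $\chi^jw_i\to0$ uniformly. Thus $\chi^j(w_{1i}-\eps w_{2i})=(\partial_1-\eps\partial_2)(\chi^jw_i)\rightharpoonup0$ for $i=1,2$, and so
\begin{equation}\label{eq:limits}
\chi^jw_{22}\rightharpoonup b,\qquad\chi^jw_{12}\rightharpoonup\eps b,\qquad\chi^jw_{11}\rightharpoonup\eps^2b.
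\end{equation}
Put $S:=u_{11}\cdot w_{22}-2u_{12}\cdot w_{12}+u_{22}\cdot w_{11}$. Subtracting the equations \eqref{eq:MA} for $u^j$ and $u$ gives
\[
f^j-f=S+w_{11}\cdot w_{22}-|w_{12}|^2\le S+2\Lambda|w_{11}|.
\]
Consequently,
\[
|w_{11}|^2\ge4\eps^2\Lambda|w_{11}|-4\eps^4\Lambda^2\ge2\eps^2(f^j-f-S)-4\eps^4\Lambda^2.
\]
By \eqref{eq:limits}, the lower limit in \eqref{eq:expand} is therefore at least
\[
\int\Big(2\eps^2u_{11}\cdot b+2\eps^2a-2\eps^2\big(u_{11}-2\eps u_{12}+\eps^2u_{22}\big)\cdot b-4\eps^4\Lambda^2\Big)\mu.
\]
The two terms containing $u_{11}\cdot b$ cancel. What remains of the bracket is at least $2\eps^2a-(8|\eps|^3+8\eps^4)\Lambda^2$. This finishes the proof.
\end{proof}

To see how the two parts interact, suppose that $f=\phi_{22}$. By (ii), an oscillation of $\phi$ in the direction $(\eps,1)$ raises the weighted mean of $|u_{11}|^2$ by at least twice as much as that of $\phi_{11}$, up to an error of higher order in $\eps$. By (i), an oscillation in the direction $(1,0)$ can lower the mean of $\phi_{11}$ by an amount of order $\tau$, while that of $|u_{11}|^2$ drops only by order $\tau^2$. Alternating the two returns $D^2\phi$ to its initial value on the support of the weight and leaves a net gain in $|u_{11}|^2$.

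\begin{proposition}[an unsolvable Gauss equation]\label{prop:plane}
Let $f_0\in C(\overline Q)$. Let $\cD$ be a linear differential operator of second order with coefficients in $C(\overline Q)$, in which the coefficient of $\partial_{22}$ equals one. For all $\Lambda\ge1$ and $\delta\in(0,1]$ there is $\phi\in C_c^\infty(Q)$ with $|D^2\phi|\le8\delta$ such that $\cA(f_0+\cD\phi)$ is empty.
\end{proposition}

\begin{proof}
Suppose that $\cA(f_0+\cD\phi)$ is nonempty for every such $\phi$. We reach a contradiction in four steps.

\medskip\noindent\textbf{Step 1: Parameters.}
Let $\mathsf p(x,\xi)$ be the quadratic form given by the leading coefficients of $\cD$. There is $C_1$ such that $|\mathsf p(x,(\pm\eps,1))-1|\le C_1\eps$ for $0\le\eps\le1$. We choose $\tau$, an integer $n\geq1$ and $\eps>0$ with
\begin{equation}\label{eq:param}
\tau=\frac{\delta}{8\Lambda^2},\qquad2n\eps^2=1,\qquad(4C_1+32\Lambda^2)\eps\le\frac{\delta\tau}8.
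\end{equation}
We also fix smooth $2\pi$-periodic functions $\gamma,\beta,\chi$ such that $\chi\geq0$ has mean one and
\[
|\gamma''|\le1,\qquad0\le\beta\le1,\qquad\gamma''=1\text{ on }\supp\beta,\qquad\beta=1\text{ on }\supp\chi.
\]

\medskip\noindent\textbf{Step 2: Construction.}
We repeatedly update a triple $(\phi,\theta,\mu)$ of functions in $C_c^\infty(Q)$ with $0\le\theta\le1$, $\mu\ge0$ and $\theta\mu=\mu$. We start from any such triple with $\phi=0$ and $\int\mu=1$, and perform a fixed number of rounds, greater than $8\Lambda^2/(\delta\tau)$. A round consists of $4n+1$ moves. Each move has its own integer frequency $j$.

In the \emph{opening move} we set $c:=\cos(jx_1)$ and replace the triple by
\[
\big(\phi+\delta j^{-2}\theta c,\ \ \theta,\ \ (1+\tau c)\mu\big).
\]
The function $c$ stays fixed for the rest of the round. In the other $4n$ moves, the pair $(\sigma,\xi)$ runs $n$ times through the cycle
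\begin{equation}\label{eq:cycle}
\big(1,(\eps,1)\big),\qquad\big(-1,(0,1)\big),\qquad\big(1,(-\eps,1)\big),\qquad\big(-1,(0,1)\big),
\end{equation}
and we replace the triple by
\[
\big(\phi+\sigma\delta j^{-2}\theta c\,\gamma(j\xi\cdot x),\ \ \theta\,\beta(j\xi\cdot x),\ \ \mu\,\chi(j\xi\cdot x)\big).
\]
All moves preserve the stated properties of $\theta$ and $\mu$.

The total number of moves is known in advance, and each frequency is chosen after all the earlier ones. We write $o(1)$ for quantities that can be made as small as we wish by taking each frequency large enough in turn. Averaging over the periodic factors shows that after every move
\begin{equation}\label{eq:moments}
\int\mu=1+o(1),\qquad\int c\mu=\frac\tau2+o(1),
\end{equation}
where $c$ belongs to the current round.

\medskip\noindent\textbf{Step 3: The Hessian stays bounded.}
Number all moves consecutively, and let $\theta_k$ be the value of $\theta$ after move $k$. This move adds $\theta_{k-1}s_kH_k+o(1)$ to $D^2\phi$, uniformly in $Q$. Here $s_k=1$ and $H_k=-\delta c\,e_1\otimes e_1$ for an opening move, whereas $s_k=\gamma''(j\xi\cdot x)$ and $H_k=\sigma\delta c\,\xi\otimes\xi$ for the others.

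The sum of $\sigma\,\xi\otimes\xi$ over \eqref{eq:cycle} is $2\eps^2e_1\otimes e_1$, and its partial sums have norm at most $2$. Since $2n\eps^2=1$, the matrices $H_k$ sum to zero over each round, and $|\sum_{k\le m}H_k|\le3\delta$ for all $m$. At each point the sequence $\theta_k\in[0,1]$ is nonincreasing, so summation by parts gives $|\sum_{k\le m}\theta_{k-1}H_k|\le3\delta$.

Moreover, $s_k(x)\ne1$ implies $\theta_k(x)=0$. Hence $\theta_{k-1}(s_k-1)H_k$ is nonzero at $x$ for at most one $k$, and its norm is at most $4\delta$. We conclude that $|D^2\phi|\le7\delta+o(1)\le8\delta$ after every move. By our assumption and \eqref{eq:moments},
\begin{equation}\label{eq:cap}
0\le\cE(f_0+\cD\phi,\mu)\le2\Lambda^2\qquad\text{at all times.}
\end{equation}

\medskip\noindent\textbf{Step 4: Each round increases $\cE$.}
Consider one move. Let $f$ and $f^j$ be the values of $f_0+\cD\phi$ before and after it. Then $f^j\rightharpoonup f$ as $j\to\infty$, because $\cos$ and $\gamma''$ have mean zero. By Lemma \ref{lem:osc}(i), applied to the profile $1+\tau\cos$, an opening move lowers $\cE$ by at most $4\Lambda^2\tau^2+o(1)=\delta\tau/2+o(1)$.

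For the other moves we have $\chi\gamma''=\chi$, and thus $\chi^j(f^j-f)\rightharpoonup a:=\sigma\delta\theta c\,\mathsf p(\cdot,\xi)$. We apply Lemma \ref{lem:osc}(ii). A move with $\xi=(0,1)$ lowers $\cE$ by at most $o(1)$. For a move with $\xi=(\pm\eps,1)$ we have $\sigma=1$, and $\theta\mu=\mu$ together with \eqref{eq:moments} gives $\int a\mu\ge\delta\tau/2-2C_1\eps-o(1)$. There are $2n$ such moves in a round. In view of \eqref{eq:param}, the round increases $\cE$ by at least
\[
-\frac{\delta\tau}2+2n\Big(2\eps^2\Big(\frac{\delta\tau}2-2C_1\eps\Big)-32\Lambda^2\eps^3\Big)-o(1)
=\frac{\delta\tau}2-(4C_1+32\Lambda^2)\eps-o(1)\ge\frac{\delta\tau}4.
\]
After more than $8\Lambda^2/(\delta\tau)$ rounds this contradicts \eqref{eq:cap}.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:smooth}}]
Choose coordinates $(x_1,x_2,x')$ near a closed cube $[-1,1]^d$ contained in $\cO$. Fix $\zeta\in C_c^\infty((-1,1)^{d-2})$ with $\zeta(0)=1$; if $d=2$, let $\zeta=1$. For $\phi\in C_c^\infty(Q)$ we set
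\[
g:=\Big(1-\frac{2\phi(x_1,x_2)\zeta(x')}{(g_0)_{11}}\Big)g_0 .
\]
There is $\delta'\in(0,1]$ such that $|D^2\phi|\le8\delta'$ implies $g\ge g_0/2$ and $\|g-g_0\|_{C^2}\le\delta$. On the slice $x'=0$ we have $(\cR g)_{1212}=f_0+\cD\phi$, with $f_0$ and $\cD$ as in Proposition \ref{prop:plane}.

Suppose that $u$ is a $C^{1,1}$ isometric immersion of $(\cO,g)$ with $|B|\le\Lambda$. By \eqref{eq:B}, the first derivatives of $u$ are $\Lambda'$-Lipschitz on the cube, where $\Lambda'\geq1$ is independent of $\phi$ and $u$. By \eqref{eq:gauss} in two variables, the restriction of $u$ to the slice belongs to the class $\cA(f_0+\cD\phi)$ with constant $\Lambda'$. It remains to take the function $\phi$ that Proposition \ref{prop:plane} provides for $\Lambda'$ and $\delta'$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:fail}}]
Take countably many closed coordinate cubes $K_i$ such that every nonempty open set contains one of them. Let $\mathcal F_{i,n}$ be the set of $C^2$ metrics that are induced on $K_i$ by a map into $\ell^2$ with $n$-Lipschitz first derivatives. Every metric considered in the theorem lies in some $\mathcal F_{i,n}$.

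Each $\mathcal F_{i,n}$ is closed by Lemma \ref{lem:comp} (compactness). If it had nonempty interior, it would contain a $C^2$-neighborhood of a smooth metric $g_0$. By \eqref{eq:B}, all metrics close to $g_0$ would then have isometric immersions of the interior of $K_i$ with a common bound on $B$. This contradicts Theorem \ref{thm:smooth}. Since the perturbations in that theorem are conformal, the same argument works in a conformal class. Both spaces of metrics are open subsets of Banach spaces, so Baire's theorem gives the last assertion.
\end{proof}

\begin{remark}[independence of parametrizations]
A distance-preserving homeomorphism between Lipschitz metrics is a $C^1$ diffeomorphism \cite{Tay}. Its components solve Poisson equations with bounded data, so they lie in $\WW^{2,2}_{\mathrm{loc}}$. The transformation rule for Christoffel symbols then shows that it is of class $C^{1,1}$. Therefore, for the generic metric of Theorem \ref{thm:fail}, no open subset of $M$ is intrinsically isometric to a $C^{1,1}$ submanifold of any $\RR^N$.
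\end{remark}

\begin{remark}[role of positivity]
By \eqref{eq:free} and a partition of unity, every $C^2$ metric can be written as $4\,du_0\odot dw=d(u_0+w)^2-d(u_0-w)^2$ with $w\in C^2$. Thus $C^2$ isometric immersions into pseudo-Euclidean spaces always exist. The obstruction comes from the positive definiteness of the target, which we used in Lemma \ref{lem:osc}.
\end{remark}

\subsection{Existence of \texorpdfstring{$\WW^{2,q}$}{W2,q} embeddings}\label{sec:exist}

In view of \eqref{eq:split}, the task is to realize a tensor $f\,d\varphi^2$ with $f\in\WW^{2,p}$ by a map in $\WW^{2,2p}$, up to a small error in $\YY$. We cut $f$ into nonnegative layers with second derivatives of size $4^k$, and realize each layer by a map with second derivatives of size $2^k$. The latter step uses Nash's spirals \cite{Nash54}, localized at a scale determined by the size of the layer, in the spirit of Fefferman and Phong \cite{FP}.

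\begin{lemma}[realization of one layer]\label{lem:twist}
Let $\varphi$ be a linear function on $\RR^d$, and let $k\ge0$ and $A\ge1$. Let $F\in C^{1,1}(\RR^d)$ be bounded and nonnegative, with $|D^2F|\le12\cdot4^k$. There are $C^{1,1}$ maps $U:\RR^d\to\RR^4$ and $Z:\RR^d\to\RR^2$ that vanish on $\{F=0\}$ and satisfy
\[
dU^2=F\,d\varphi^2+dZ^2,\qquad|\nabla U|+|\nabla Z|\le C\sqrt F,\qquad|D^2U|\le CA2^k,\qquad|D^2Z|\le CA^{-1}2^k.
\]
The constant $C$ depends only on $d$ and $\varphi$. For fixed $k$ and $A$, the value $U(x)$ is a fixed continuous function of $(F(x),\varphi(x))$.
\end{lemma}

\begin{proof}
Choose $\psi\in C_c^\infty((\frac14,4))$ with $\sum_{i\in\mathbb Z}\psi(4^it)^2=1$ for $t>0$. Put $a_i:=\sqrt F\,\psi(4^iF)$, so that $\sum_ia_i^2=F$. As $F\ge0$, Taylor's formula gives $|\nabla F|^2\le24\cdot4^kF$. On the support of $a_i$ the function $F$ is comparable to $4^{-i}$, and the chain rule yields
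\[
|D^na_i|\le C2^{-i}2^{n(i+k)},\qquad n=0,1,2.
\]
With $\omega_i:=A2^{i+k}$ we define $Z^i:=a_i/\omega_i$ and $U^i:=Z^i(\cos\omega_i\varphi,\sin\omega_i\varphi)$. Then $(dU^i)^2=a_i^2\,d\varphi^2+(dZ^i)^2$, and
\[
|U^i|=|Z^i|\le C4^{-i},\qquad|\nabla U^i|+|\nabla Z^i|\le C2^{-i},\qquad|D^2U^i|\le CA2^k,\qquad|D^2Z^i|\le CA^{-1}2^k.
\]
Let $U:=(\sum_{i\text{ even}}U^i,\sum_{i\text{ odd}}U^i)$, and define $Z$ likewise. The terms of each sum have disjoint supports, and they vanish for very negative $i$. The sums converge in $C^1$ with uniformly bounded second derivatives. All assertions follow.
\end{proof}

There are infinitely many layers but only finitely many target coordinates. We therefore let distant layers share coordinates. By \eqref{eq:polar}, their interaction has small curvature.

\begin{proposition}[approximate realization]\label{prop:approx}
Let $K$ be a compact subset of a chart $\cV_i$, let $\varphi$ be linear in this chart, and let $\eta>0$. Let $\cB$ be the set of functions $f$ supported in $K$ with $\|f\|_{2,p;\cV_i}\le1$. There are an integer $m$ and maps
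\[
\cB\ni f\mapsto\bar f\in\WW^{2,q}(M),\qquad\cB\ni f\mapsto U\in\WW^{2,q}(M;\RR^{4m})
\]
that have bounded range and are continuous from $C^0$ to $C^1$, such that $\bar f$ and $U$ are supported in a fixed compact subset of $\cV_i$ and
\[
\big\|dU^2-(f-\bar f)\,d\varphi^2\big\|_\YY\le\eta.
\]
\end{proposition}

\begin{proof}
We use parameters $L,A\ge1$ and integers $m,k_0\ge1$, to be chosen in this order. The constants $C$ do not depend on them or on $f$.

\medskip\noindent\textbf{Step 1: Construction.}
Take $f_k$, $P_k$, $F_k$, $W$ and $\kappa>0$ from Lemma \ref{lem:trunc} (truncation with nonnegative layers). Fix a compact neighborhood $K'\subset\cV_i$ of $K$. If $k_0$ is large in terms of $L$, then $f_k,P_k,F_k$ are supported in $K'$ for all $k\ge k_0$. Below, all indices are at least $k_0$. We set $\bar f:=f_{k_0}$ and $P:=\sum_kP_k$, so that
\[
\sum_kF_k=f-\bar f+P
\]
with uniform convergence. Let $U_k,Z_k$ be the maps that Lemma \ref{lem:twist} assigns to $F_k$. They vanish on $\{P_k=0\}$, and so do their second derivatives almost everywhere. Hence
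\begin{equation}\label{eq:sums}
\sum_k\big(|\nabla U_k|+|\nabla Z_k|\big)\le C2^{-\kappa k_0},\qquad\sum_k\big(|D^2U_k|+|D^2Z_k|\big)\le CAW.
\end{equation}
We group the layers by residues modulo $m$:
\[
U:=\Big(\sum_{k\equiv r\ (\mathrm{mod}\ m)}U_k\Big)_{r=0}^{m-1}.
\]
Since $\|W\|_{0,q}^2=\|W^2\|_{0,p}\le CL^{d/p}$, these series converge in $\WW^{2,q}$, and $U$ is bounded there independently of $f$. So is $\bar f$.

The functions $\bar f$ and $U_k$ depend continuously on $f$ in the uniform norm, and $|U_k|\le C2^{-\kappa k}$. Thus $U$ also depends continuously on $f$ in the uniform norm. The compact embedding $\WW^{2,q}\subset C^1$ upgrades this to continuity in $C^1$.

\medskip\noindent\textbf{Step 2: The error.}
We have $dU^2-(f-\bar f)\,d\varphi^2=P\,d\varphi^2+S$, where
\[
S:=\sum_kdZ_k^2+2\sum_{\substack{j<k\\ j\equiv k\ (\mathrm{mod}\ m)}}dU_j\odot dU_k.
\]
Observe that $\sum_k4^k1_{\{P_k>0\}}\le W^2$. This gives $|D^2P|\le2L^{-2}W^2$. In the second sum defining $S$ we have $j\le k-m$, so \eqref{eq:polar} and Lemma \ref{lem:twist} yield
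\[
|\cR S|\le C\sum_k1_{\{P_k>0\}}\Big(A^{-2}4^k+A^22^k\sum_{j\le k-m}2^j\Big)\le C\big(A^{-2}+A^22^{-m}\big)W^2.
\]
In addition, $|\nabla S|\le CA2^{-\kappa k_0}W$ by \eqref{eq:sums}. The same bounds show that the series for $P$ and $S$ converge in $\WW^{2,p}$ and $\YY$, respectively. By Lemma \ref{lem:Y}(ii) and (iii),
\[
\|P\,d\varphi^2+S\|_\YY\le CL^{d/p}\big(L^{-2}+A^{-2}+A^22^{-m}+A2^{-\kappa k_0}\big).
\]
Because $d/p<2$, we can choose $L$, then $A$, then $m$ and $k_0$, so that the right-hand side is at most $\eta$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:embed}}]
If (i) holds, then $g=du^2\in\YY$ by Lemma \ref{lem:Y}(iii), which is (ii). Conversely, let $g\in\YY$. Take a smooth free map $u_0$ and scale it so that $g-du_0^2$ is positive definite. We proceed in three steps.

\medskip\noindent\textbf{Step 1: An approximate solution operator.}
Given $E\in\cK$, we decompose it as in \eqref{eq:split} and apply Proposition \ref{prop:approx} to each $f_\alpha(E)$. We take $\eta$ so small that the errors add up to at most $\frac12$. Let $U(E)$ be the orthogonal sum of the resulting maps $U_\alpha$. By \eqref{eq:free} with $v=0$, we have $\bar f_\alpha\,d\varphi_\alpha^2=2\,du_0\odot dw_\alpha$, where $w_\alpha$ is $\bar f_\alpha$ times a smooth vector field. With $w(E):=TE+\sum_\alpha w_\alpha$ we obtain
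\begin{equation}\label{eq:half}
\big\|E-2\,du_0\odot dw(E)-dU(E)^2\big\|_\YY\le\tfrac12,\qquad\forall E\in\cK.
\end{equation}
The maps $w$ and $U$ have bounded range in $\WW^{2,q}$.

They are also continuous from $C^0$ to $C^1$. Indeed, a uniformly convergent sequence in $\cK$ converges weakly in $\YY$ by Lemma \ref{lem:Y}(i). By the compact Sobolev embeddings, its images under $T$ and $f_\alpha$ converge in $C^1$ and $C^0$, respectively. We then use the continuity in Proposition \ref{prop:approx}.

\medskip\noindent\textbf{Step 2: A fixed point.}
By Lemma \ref{lem:Y}(iii) there is $\delta>0$ such that $\delta\|dw(E)^2\|_\YY\le\frac14$ for all $E\in\cK$. Let $h\in\YY$ satisfy $\|h\|_\YY\le\frac14$, and define
\[
\Phi(E):=h+E-2\,du_0\odot dw(E)-dU(E)^2-\delta\,dw(E)^2.
\]
By \eqref{eq:half}, $\Phi$ maps $\cK$ into itself. It is continuous in the uniform norm, in which the convex set $\cK$ is compact. Schauder's theorem gives $E\in\cK$ with $\Phi(E)=E$. For the corresponding $w$ and $U$ this means
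\begin{equation}\label{eq:exact}
d(u_0+\delta w)^2+d(\sqrt\delta\,U)^2=du_0^2+\delta h.
\end{equation}

\medskip\noindent\textbf{Step 3: Conclusion.}
Smooth tensors are dense in $\YY\subset C^0$. Hence there is a smooth Riemannian metric $g_1$ such that $h:=\delta^{-1}(g-du_0^2-g_1)$ satisfies $\|h\|_\YY\le\frac14$. By Nash's theorem \cite{Nash56}, $(M,g_1)$ has a smooth isometric embedding $u_1$ in a Euclidean space whose dimension depends only on $d$. In view of \eqref{eq:exact}, the map
\[
u:=\big(u_0+\delta w,\ \sqrt\delta\,U,\ u_1\big)\in\WW^{2,q}
\]
satisfies $du^2=g$. It is an embedding because $u_1$ is one. The number of its components depends only on $M$ and $q$.
\end{proof}

\subsection{The Laplace--Beltrami problem on \texorpdfstring{$\G$}{Gamma}}\label{sec:LB}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:LB}}]
We identify functions on $\G$ with functions on $M$. In a chart,
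\[
\Delta_\G=\Delta_g=\sum_{i,j}g^{ij}\partial_{ij}+\sum_ib^i\partial_i,\qquad g^{ij}\in C^0,\quad b^i\in\LL^q.
\]

\smallskip\noindent\textbf{Necessity.}
Suppose that $\G=u(M)$ has $\WW^{2,q}$-regularity. For $v\in C^\infty(M)$, the function $\Delta_gv$ lies in $\LL^q$ and has zero mean. Weak solutions in $\WW^{1,q}\subset\WW^{1,2}$ are unique up to constants, so $\nabla_\G v\in\WW^{1,q}$. Taking $v=x_j$ near a given point shows that $\sum_ig^{ij}\partial_iu\in\WW^{1,q}$ there. Since $g\in\WW^{1,q}$, we obtain $u\in\WW^{2,q}$. Theorem \ref{thm:embed} now gives $\Riem(g)\in\LL^{q/2}$.

\smallskip\noindent\textbf{Sufficiency.}
Let $u\in\WW^{2,q}$ be given by Theorem \ref{thm:embed}, and let $1<r\le q$. Since $q>d$, the first-order part of $\Delta_g$ is compact from $\WW^{2,r}$ to $\LL^r$. The interior $\WW^{2,r}$-estimate for continuous leading coefficients \cite[Theorem 9.11]{GT} therefore gives $\|v\|_{2,r}\le C(\|\Delta_gv\|_{0,r}+\|v\|_{0,r})$. Thus $\Delta_g:\WW^{2,r}(M)\to\LL^r(M)$ is semi-Fredholm. The same holds along the segment joining $g$ to a smooth metric, so the index is zero.

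For $r=q$ the kernel consists of the constants, and hence the range consists of all functions with zero mean. By density and closedness of the range, the latter is also true for $r<q$. The open mapping theorem provides a solution with $\|v\|_{2,r}\le C\|f\|_{0,r}$. Finally, multiplication by $g^{ij}\partial_iu\in\WW^{1,q}$ is bounded on $\WW^{1,r}$, which gives \eqref{eq:reg}.
\end{proof}

\appendix

\section{Compactness in Hilbert spaces}\label{app:comp}

The Arzel\`a--Ascoli theorem does not apply directly to maps into $\ell^2$, but it does after an isometry of the target.

\begin{lemma}[compactness]\label{lem:comp}
Let $K\subset\RR^d$ be a closed cube, and let $(u^j)$ be bounded in $C^{1,1}(K;\ell^2)$. There are linear isometries $T^j$ from the closed span of $u^j(K)$ into $\ell^2$ such that a subsequence of $(T^ju^j)$ converges in $C^1(K;\ell^2)$.
\end{lemma}

\begin{proof}
Let $(x_i)$ be dense in $K$. The Gram--Schmidt process gives $T^j$ with $T^ju^j(x_i)\in\operatorname{span}(e_1,\dots,e_i)$ for all $i$. A diagonal subsequence converges at every $x_i$, and then uniformly by equicontinuity. For small $r>0$ we have $\|\nabla v\|_{C^0}\le C(r^{-1}\|v\|_{C^0}+r\operatorname{Lip}(\nabla v))$. Applied to differences, this shows that the subsequence is Cauchy in $C^1$.
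\end{proof}

\section{Truncation estimates in flat domains}\label{app:trunc}

The following decomposition combines the pointwise Taylor estimates of Calder\'on and Zygmund \cite{CZ} with the quadratic envelopes of Lasry and Lions \cite{LL} and Zhang \cite{Zha}. The maximal function enters the estimates but not the construction. This is why the pieces depend continuously on $f$ in the uniform norm.

\begin{lemma}[truncation with nonnegative layers]\label{lem:trunc}
Let $d/2<p<\infty$, $\kappa:=2p/d-1$ and $L\ge1$. Let $f$ be supported in a compact set $K\subset\RR^d$, with $\|f\|_{2,p}\le1$. For each integer $k\ge0$ there are $f_k,P_k\in C^{1,1}(\RR^d)$, depending continuously on $f$ in the uniform norm, such that the following holds with $F_k:=f_{k+1}-f_k+P_k$ and $C=C(d,p)$:
\begin{enumerate}
\item[(i)] $0\le F_k\le2P_k$ and $|f-f_k|+P_k\le C4^{-\kappa k}$;
\item[(ii)] $|D^2f_k|\le2\cdot4^k$ and $|D^2P_k|\le2L^{-2}4^k$, whence $|D^2F_k|\le12\cdot4^k$;
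\item[(iii)] $f_k$ and $P_k$ vanish at distance greater than $CL2^{-k}$ from $K$;
\item[(iv)] the function $W:=\sum_{k\ge0}2^k1_{\{P_k>0\}}$ satisfies $\int_{\RR^d} W^{2p}\le CL^d$.
\end{enumerate}
\end{lemma}

\begin{proof}
\textbf{Step 1: Envelopes.}
For a bounded function $h$ and $\lambda>0$, define
\[
\mathsf S_\lambda h(x):=\sup_z\big(h(x+z)-\lambda|z|^2\big),\qquad
\mathsf U_\lambda h(x):=\sup\sum_it_i\big(h(x+z_i)-\lambda|z_i|^2\big),
\]
and $\mathsf L_\lambda h:=-\mathsf U_\lambda(-h)$. The second supremum runs over finite families with $t_i\ge0$, $\sum_it_i=1$ and $\sum_it_iz_i=0$. These operators fix constants, are nonexpansive in the uniform norm, and satisfy $\mathsf L_\lambda h\le h\le\mathsf U_\lambda h\le\mathsf S_\lambda h$.

The function $\mathsf U_\lambda h-\lambda|x|^2$ is the concave envelope of $h-\lambda|x|^2$, whereas $\mathsf L_\lambda h+\lambda|x|^2$ and $\mathsf S_\lambda h+\lambda|x|^2$ are convex. If $h+\lambda|x|^2$ is convex, then $\mathsf U_\lambda h+\lambda|x|^2$ is a supremum of convex functions. In that case $\mathsf U_\lambda h\in C^{1,1}$ and $|D^2\mathsf U_\lambda h|\le2\lambda$. We set
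\[
f_k:=\mathsf U_{4^k}\mathsf L_{4^k}f,\qquad h_k:=f_{k+1}-f_k,\qquad P_k:=\mathsf U_{\lambda_k}\mathsf S_{\lambda_k}|h_k|,\qquad\lambda_k:=L^{-2}4^k.
\]
This gives the continuous dependence, part (ii), and the bounds $|h_k|\le P_k\le\sup|h_k|$. The latter imply $0\le F_k\le2P_k$.

By its definition, $\mathsf U_\lambda$ preserves any upper bound of the form $\ell+\lambda|\cdot-x|^2$ with $\ell$ affine. Likewise, $\mathsf L_\lambda$ preserves any lower bound $\ell-\lambda|\cdot-x|^2$. Using also $\frac12|y+z|^2\le|y|^2+|z|^2$ for the operator $\mathsf S_\lambda$, we obtain for each $x\in\RR^d$
\begin{align}
|f-\ell|\le4^k|\cdot-x|^2\quad&\Longrightarrow\quad|f_k-\ell|\le4^k|\cdot-x|^2,\label{eq:touch}\\
|h_k|\le\tfrac12\lambda_k|\cdot-x|^2\quad&\Longrightarrow\quad P_k(x)=0.\label{eq:vanish}
\end{align}
Since $|f|\le C$ and $|h_k|\le C$, these two implications give (iii).

\medskip\noindent\textbf{Step 2: The contact set.}
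Fix $s\in(d/2,p)$, and let $\cM$ be the Hardy--Littlewood maximal operator. By the Sobolev--Poincar\'e inequality, for each $x$ and $r>0$ there is an affine function $\ell_r$ with
\[
|f-\ell_r|\le Cr^2\big(\cM|D^2f|^s(x)\big)^{1/s}\qquad\text{on }B_r(x).
\]
If the maximal function is finite at $x$, the values and slopes of $\ell_r-\ell_{r/2}$ at $x$ are $O(r^2)$ and $O(r)$. Summing over dyadic radii, we find an affine function $\ell$ such that
\[
|f-\ell|\le\Theta(x)|\cdot-x|^2\quad\text{on }\RR^d,\qquad\Theta:=C\big(\cM|D^2f|^s\big)^{1/s}.
\]
The maximal theorem gives $\|\Theta\|_{0,p}\le C$. Hence the open sets $\Omega_k:=\{\Theta>4^k\}$ satisfy
\begin{equation}\label{eq:levels}
\sum_{k\ge0}4^{kp}|\Omega_k|\le C.
\end{equation}
Let $\rho_k(y):=\dist(y,\RR^d\setminus\Omega_k)$, and note that $\rho_{k+1}\le\rho_k$. Applying \eqref{eq:touch} at the points outside $\Omega_k$ yields
\begin{equation}\label{eq:hk}
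|f-f_k|\le2\cdot4^k\rho_k^2,\qquad|h_k|\le10\cdot4^k\rho_k^2.
\end{equation}
Since $\rho_k^d\le C|\Omega_k|\le C4^{-kp}$, we have $4^k\rho_k^2\le C4^{-\kappa k}$. This completes the proof of (i).

\medskip\noindent\textbf{Step 3: The size of the layers.}
Suppose that $P_k(x)>0$. By \eqref{eq:vanish} and \eqref{eq:hk} there is $y$ with $|y-x|<5L\rho_k(y)$. The ball $B_{\rho_k(y)}(y)$ lies in $\Omega_k\cap B_{6L\rho_k(y)}(x)$, so $\cM1_{\Omega_k}(x)\ge(6L)^{-d}$. The weak-type maximal inequality gives $|\{P_k>0\}|\le CL^d|\Omega_k|$. Finally, a sum of distinct powers of two is at most twice its largest term. Therefore
\[
\int_{\RR^d}W^{2p}\le4^p\sum_{k\ge0}4^{kp}|\{P_k>0\}|\le CL^d
\]
by \eqref{eq:levels}, which is (iv).
\end{proof}

\begin{thebibliography}{99}

\bibitem{BNS} G.~A. Benavides, R.~H. Nochetto, and M.~Shakipov. $\LL^p$-based Sobolev theory on closed manifolds of minimal regularity: Scalar elliptic equations. arXiv:2603.02163, 2026.

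\bibitem{BDN} A.~Bonito, A.~Demlow, and R.~H. Nochetto. Finite element methods for the Laplace--Beltrami operator. In \emph{Handbook of Numerical Analysis}, vol.~21, 1--103. Elsevier, 2020.

\bibitem{Bre} P.~Breuning. Immersions with bounded second fundamental form. \emph{J. Geom. Anal.}, 25:1344--1386, 2015.

\bibitem{BK} D.~Burago and B.~Kleiner. Separated nets in Euclidean space and Jacobians of biLipschitz maps. \emph{Geom. Funct. Anal.}, 8:273--282, 1998.

\bibitem{CZ} A.~P. Calder\'on and A.~Zygmund. Local properties of solutions of elliptic partial differential equations. \emph{Studia Math.}, 20:171--225, 1961.

\bibitem{CFM} S.~Conti, D.~Faraco, and F.~Maggi. A new approach to counterexamples to $L^1$ estimates: Korn's inequality, geometric rigidity, and regularity for gradients of separately convex functions. \emph{Arch. Ration. Mech. Anal.}, 175:287--300, 2005.

\bibitem{DL} C.~De~Lellis. The masterpieces of John Forbes Nash Jr. In \emph{The Abel Prize 2013--2017}. Springer, 2019.

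\bibitem{DK} D.~M. DeTurck and J.~L. Kazdan. Some regularity theorems in Riemannian geometry. \emph{Ann. Sci. \'Ecole Norm. Sup. (4)}, 14:249--260, 1981.

\bibitem{DE} G.~Dziuk and C.~M. Elliott. Finite element methods for surface PDEs. \emph{Acta Numer.}, 22:289--396, 2013.

\bibitem{FP} C.~Fefferman and D.~H. Phong. On positivity of pseudo-differential operators. \emph{Proc. Nat. Acad. Sci. U.S.A.}, 75:4673--4674, 1978.

\bibitem{GT} D.~Gilbarg and N.~S. Trudinger. \emph{Elliptic Partial Differential Equations of Second Order}. Springer, 2001.

\bibitem{Gro} M.~Gromov. Geometric, algebraic, and analytic descendants of Nash isometric embedding theorems. \emph{Bull. Amer. Math. Soc.}, 54:173--245, 2017.

\bibitem{Gun} M.~G\"unther. On the perturbation problem associated to isometric embeddings of Riemannian manifolds. \emph{Ann. Global Anal. Geom.}, 7:69--77, 1989.

\bibitem{Jac} H.~Jacobowitz. Implicit function theorems and isometric embeddings. \emph{Ann. of Math. (2)}, 95:191--225, 1972.

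\bibitem{Kal} A.~K\"all\'en. Isometric embedding of a smooth compact manifold with a metric of low regularity. \emph{Ark. Mat.}, 16:29--50, 1978.

\bibitem{Lan} J.~Langer. A compactness theorem for surfaces with $L_p$-bounded second fundamental form. \emph{Math. Ann.}, 270:223--234, 1985.

\bibitem{LL} J.-M. Lasry and P.-L. Lions. A remark on regularization in Hilbert spaces. \emph{Israel J. Math.}, 55:257--266, 1986.

\bibitem{MR} D.~Martino and T.~Rivi\`ere. Weak immersions with second fundamental form in a critical Sobolev space. arXiv:2510.10594, 2025.

\bibitem{McM} C.~T. McMullen. Lipschitz maps and nets in Euclidean space. \emph{Geom. Funct. Anal.}, 8:304--314, 1998.

\bibitem{Nash54} J.~Nash. $C^1$ isometric imbeddings. \emph{Ann. of Math. (2)}, 60:383--396, 1954.

\bibitem{Nash56} J.~Nash. The imbedding problem for Riemannian manifolds. \emph{Ann. of Math. (2)}, 63:20--63, 1956.

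\bibitem{Orn} D.~Ornstein. A non-inequality for differential operators in the $L_1$ norm. \emph{Arch. Rational Mech. Anal.}, 11:40--49, 1962.

\bibitem{Pog} A.~V. Pogorelov. An example of a two-dimensional Riemannian metric admitting no local realization in $E_3$. \emph{Soviet Math. Dokl.}, 12:729--730, 1971.

\bibitem{Tak} J.~Tak\'a\v{c}. Failure of Lang's flat chain conjecture and non-regularity of the prescribed Jacobian equation. Preprint, 2025.

\bibitem{Tay} M.~Taylor. Existence and regularity of isometries. \emph{Trans. Amer. Math. Soc.}, 358:2415--2423, 2006.

\bibitem{Zha} K.~Zhang. Compensated convexity and its applications. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, 25:743--771, 2008.

\end{thebibliography}
\end{document}
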